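\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\cc}{\mathbf c}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\TT}{\mathbb T}
\newcommand{\Cyl}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Zsp}{Z^{\mathrm{sp}}}
\newcommand{\hW}{\widehat W}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\mathrm{err}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\gd}{gd}

\title[The Cardy--Peschel formula for the six-vertex model]{The Cardy--Peschel formula for the six-vertex model on quadrangulated surfaces}
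\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega$ be a surface made of finitely many squares, of any genus, with arbitrary cone points and corners. We consider the height function of the six-vertex model with weights $\mathbf a=\mathbf b=1$, $1\le\cc\le2$, on the subdivision $\Omega_N$ of mesh $1/N$, with flat boundary conditions. We prove that the logarithm of its partition function equals
\[
A|\Omega_N|+B|\partial\Omega_N|+C_\Omega\log N+\sum\nolimits_pD_p(N)+\log\cZ(\Omega)+o(1).
\]
Here $C_\Omega$ is the coefficient predicted by Cardy and Peschel for central charge one, $D_p(N)$ is a slowly varying contribution of the singularity $p$, and $\cZ(\Omega)$ is the partition function of the free field, given by the zeta-regularized determinant of the Laplacian. The range of weights includes square ice. The proof combines reflection positivity, the full-plane scaling limit of the height function, and the asymptotics of one eigenvalue of the transfer matrix.
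\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a compact connected orientable surface, with or without boundary, made of finitely many unit squares. It is flat away from finitely many cone points, and its boundary is straight away from finitely many corners. The angles at these \emph{singularities} are arbitrary multiples of $\pi/2$. For even $N$, we divide each square into $N^2$ smaller ones and rescale these to unit size. We call the result $\Omega_N$, and write $|\Omega_N|$ and $|\partial\Omega_N|$ for the numbers of its squares and of its boundary edges.

The graph $\Omega_N$ is bipartite, and we call \emph{even} the class that contains the vertices of $\Omega$. A \emph{height function} is a map $h$ from the vertices to $\Z$ that changes by $\pm1$ along each edge, is even at even vertices, and vanishes at the even vertices of the boundary. If there is no boundary, we identify functions that differ by a constant. We study
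\[
Z(\Omega_N)=\sum_h\cc^{\#\{\text{squares in which each diagonal joins equal heights}\}},\qquad 1\le\cc\le2 .
\]
This is the six-vertex model with weights $\mathbf a=\mathbf b=1$ and $\cc$, in a range where it is critical. It is square ice for $\cc=1$, and it is a model of free fermions only for $\cc=\sqrt2$.

Put $g=\frac2\pi\arcsin\frac\cc2$. Let $\Delta_\Omega\ge0$ be the Friedrichs extension of the Laplacian with Dirichlet boundary conditions, and let $\det\Delta_\Omega$ be the zeta-regularized product of its non-zero eigenvalues. Define
\[
\cZ(\Omega)=(\det\Delta_\Omega)^{-1/2}\ \text{ if }\partial\Omega\ne\emptyset,\qquad
\cZ(\Omega)=\big(g\,|\Omega|/\det\Delta_\Omega\big)^{1/2}\ \text{ if }\partial\Omega=\emptyset,
\]
where $|\Omega|$ is the area. We prove the following.

\begin{thm}\label{thm:main}
Let $1\le\cc\le2$. As $N\to\infty$ along even integers,
\begin{equation}\label{eq:main}
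\log Z(\Omega_N)=A|\Omega_N|+B|\partial\Omega_N|+C_\Omega\log N+\sum_pD_p(N)+\log\cZ(\Omega)+o(1),
\end{equation}
where the sum is over the singularities of $\Omega$, and:
\begin{itemize}
\item $A$ and $B$ depend only on $\cc$, and $A$ is Lieb's free energy \eqref{eq:A};
\item $C_\Omega$ does not depend on $\cc$, and is given in terms of the angles $\alpha_p$ by
\[
C_\Omega=\frac1{12}\sum_{\text{cone points}}\Big(\frac{2\pi}{\alpha_p}-\frac{\alpha_p}{2\pi}\Big)+\frac1{24}\sum_{\text{corners}}\Big(\frac{\pi}{\alpha_p}-\frac{\alpha_p}{\pi}\Big);
\]
\item $D_p(N)$ depends only on $\cc$, $N$, $\alpha_p$, and on whether $p$ is a cone point or a corner. It is slowly varying,
\begin{equation}\label{eq:slow}
\max_{N\le N'\le2N}|D_p(N')-D_p(N)|\to0,
\end{equation}
and in particular $D_p(N)=o(\log N)$.
\end{itemize}
\end{thm}

For example, the number of ice configurations on the surface of an $N\times N\times N$ cube is $(4/3)^{9N^2}N^{7/18+o(1)}$. If two surfaces $\Omega,\Omega'$ have the same area, boundary length and singularities, then all local terms cancel, and
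\[
Z(\Omega_N)/Z(\Omega'_N)\longrightarrow(\det\Delta_{\Omega'}/\det\Delta_\Omega)^{1/2}\qquad\text{for every }\cc\in[1,2].
\]

Cardy and Peschel \cite{CP} predicted an expansion of this form for every critical planar model, following the work of Bl\"ote, Cardy and Nightingale \cite{BCN} and Affleck \cite{Aff} on cylinders. For the determinant of the discrete Laplacian, that is, for the Gaussian free field and for spanning trees, it was obtained by Duplantier and David \cite{DD} on rectangles and tori, by Kenyon \cite{Ken} on rectilinear polygons, by Finski \cite{Fin} on half-translation surfaces, and by Greenblatt \cite{Gre} on polygons with rational slopes. Izyurov and Khristoforov \cite{IK} proved it on all quadrangulated and triangulated surfaces, and recalled the general prediction as a motivation. Theorem~\ref{thm:main} is the counterpart of their theorem for a family of interacting models. Away from determinantal models, the central charge has been computed for weak perturbations of the Ising model on tori \cite{GM}. We know of no earlier derivation in the literature of the corner terms, the cone terms, or their accompanying constant for the six-vertex model at $\cc\ne\sqrt2$.

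We rely on three results about the model. The first is the convergence of the full-plane height function to the free field. It is due to Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM} for $\sqrt3\le\cc\le2$; for $\cc<\sqrt3$ we use the preprint \cite{OAI1}. The second is the circuit estimate of \cite{DKMO}. The third is the identification of the leading eigenvector of the transfer matrix by Yang and Yang \cite{YY}. Convergence in planar domains has also been established recently \cite{ADHLM,OAI2}; we do not use it.

Convergence of the height function does not by itself determine the partition function. An independent critical system placed next to the height function would leave the former unchanged and would change the latter. Our task is to rule out such hidden degrees of freedom, and we do so through the quotient $W=Ze^{-A\cdot\text{area}}/\cZ$.

We first show that the height function converges to the free field on flat surfaces of any topology, by a lattice version of the Reeh--Schlieder argument \cite{RS}. It follows that $W$ is itself reflection positive; this is the key formula \eqref{eq:key}. The Bethe ansatz shows that $W$ has no Casimir energy on a cylinder. Exchanging the two directions of a torus then forces equality in the Cauchy--Schwarz inequality for $W$. This step is modelled on Cardy's modular argument \cite{Car} and on the fact that a unitary coset theory of central charge zero is trivial \cite{GKO}. The equality propagates from tori to cylinders and from cylinders to strips, so that cutting a strip changes $W$ by a local factor. Finally, we remove small neighbourhoods of the vertices of $\Omega$ and cut what remains into identical pieces. Cutting was also the method of \cite{Ken}, where it relies on exact formulae for dimers.

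Two limitations should be stated. We have no rate of convergence, and so we do not prove that $D_p(N)$ has a limit, as it does in \cite{IK}. Also, we count single-valued height functions with flat boundary values, and do not treat Neumann conditions or non-zero periods.

\section{Heights, spins and percolation}\label{sec:model}

From now on, a \emph{surface} $S$ is tiled by unit squares grouped in $2\times2$ blocks. It may be disconnected, and $Z$ and $\cZ$ are multiplicative over components. We consider sequences $S=S_N$ such that $S/N$ converges to a surface glued from finitely many rectangles, with a fixed gluing pattern and convergent side lengths. Constants $C,c,a>0$ may depend on the limit but not on $N$, and $X\sim Y$ means $X/Y\to1$.

We write $\TT_{L,M}$ and $\Cyl_{L,M}$ for the torus and the cylinder of circumference $L$ and height $M$. The ball $\cB_r(p)$ is the union of the $r\times r$ squares around a vertex $p$. For a test function $\rho$ we put $h(\rho)=\int\rho(z)h(Nz)\,dz$, with $h$ constant on dual faces.

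We use the representation of \cite{Lis,GP,GL}. Each square has an even and an odd diagonal, and the even diagonals form a graph $\LL$. A configuration consists of:
\begin{itemize}
\item \emph{spins} $\sigma=\pm1$ at the even vertices, equal to $+1$ on $\partial S$;
\item \emph{colours} $s=\pm1$ at the odd vertices;
\item a set $\omega$ of \emph{open} even diagonals. The odd diagonals of the remaining squares form $\omega^*$.
\end{itemize}
We require that $\sigma$ be constant along $\omega$ and that $s$ be constant along $\omega^*$. The weight is $(\cc-1)^{n(\sigma,\omega)}$, where $n(\sigma,\omega)$ counts the closed even diagonals with equal spins at their ends. Let $\Zsp(S)$ be the total weight and $\PP$ the normalized measure.

Summing over $\omega$ gives the six-vertex weights for the increments $h(v)-h(u)=\sigma(u)s(v)$, where $u$ is even and $v$ is an odd neighbour. The periods of $h$, and its differences between boundary components, lie in $4\Z$. Let $\cA$ be the event that they all vanish. For connected $S$ we have $Z(S)=\Zsp(S)\PP(\cA)$ if $S$ has a boundary, and half of this otherwise.

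Given $(\sigma,\omega)$, the clusters of $\omega^*$ have independent uniform colours. This has a consequence that we use twice.
\begin{quote}
(RW) Along a sequence of nested clusters of $\omega$, each separated from the next by one cluster of $\omega^*$, the height performs twice a simple random walk. It makes one step at each change of spin.
\end{quote}
The marginal weight of $(\sigma,\omega)$ is $(\cc-1)^{n(\sigma,\omega)}2^{k(\omega^*)}$, where $k$ counts clusters. Let $\nu$ be the probability measure with weights $(\cc-1)^{n(\sigma,\omega)}2^{|\omega|+k(\omega)}$, all even boundary vertices being identified. By Euler's formula, $\PP$ has a density $w$ with respect to $\nu$ that is bounded above and below, and depends only on the homology of $(S,\partial S)$ carried by $\omega$.

A set $E$ of edges of $\LL$ is \emph{positive} if its edges are open and carry the spin $+$, and \emph{negative} is defined likewise. We write $\nu(\,\cdot\,|E)$ for the measure conditioned on $E$ being positive. A \emph{barrier} is a positive circuit, or a positive path with both ends on $\partial S$. A \emph{tube} is a flat polygonal annulus, or a flat polygonal band with both ends on $\partial S$. A configuration on a set of edges always includes the spins at their endpoints.

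The next lemmas are of a standard kind, cf.\ \cite{DST,GL}, and we prove them in Section~\ref{sec:lemmas}. Their constants depend on the shapes involved but not on the scale, once the scale is large.

\begin{lem}[Barriers]\label{lem:rsw}
Condition $\nu$ on any configuration outside a tube and on the positivity of any set of edges. Then a barrier runs along the tube with probability at least $c$. In particular, a barrier in $\cB_R(p)$ surrounds $\cB_r(p)$ with probability at least $1-C(r/R)^a$. The same holds for negative circuits in tubes that avoid $\partial S$ and the conditioned edges.
\end{lem}

\begin{lem}[Mixing]\label{lem:mix}
Let $U\subset U^+$ be two rectangles or balls such that $U^+\setminus U$ is a tube. For any event $\cE$ depending on $(\sigma,\omega)$ in $U$, any set of edges $E$, and any configurations $\xi,\xi'$ outside $U^+$,
\[
\nu(\cE\,|\,\xi,E)\le C\,\nu(\cE\,|\,\xi',E).
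\]
If $U=\cB_r(p)$ and $U^+=\cB_R(p)$ with $r/R$ small, one can take $C=1+O((r/R)^a)$.
\end{lem}

\begin{cor}\label{cor:pert}
Let $E\subset E'$ differ only inside $\cB_r(p)$, and let $\xi$ be a configuration on some edges outside $\cB_R(p)$. Let $\Phi$ be a function of $(\sigma,\omega)$ with $|\Phi|\le1$. Suppose that $\Phi$ does not depend on the configuration in $\cB_{\sqrt{rR}}(p)$ whenever a barrier in $\cB_R(p)$ surrounds that ball. Then
\[
\big|\nu[\Phi\,|\,\xi,E]-\nu[\Phi\,|\,\xi,E']\big|\le C(r/R)^a .
\]
\end{cor}

This follows from the two lemmas and Bayes' rule. It applies to $w$, and to the conditional expectation, given $(\sigma,\omega)$, of any bounded function of the spins and colours outside $\cB_R(p)$. Hence it holds for such functions under $\PP$ as well.

\begin{lem}[Crossings]\label{lem:cross}
Let $V$ be a rectangle with sides along the edges or the diagonals of the squares, and let $V'\subset S$ be its reflection in one side. Under any conditioning of $\nu$ outside $V\cup V'$, the number of clusters of $\omega|_V$ or of $\omega^*|_V$ that cross $V$ parallel to that side has an exponential tail.
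\end{lem}

\begin{lem}[Second moment]\label{lem:mom}
Let $\rho$ be supported in a small flat ball of radius $r$, with $|\rho|\le r^{-2}$. Suppose that $\rho$ has mean zero, or that the ball is within distance $Cr$ of $\partial S$ and $h$ is counted from the nearby boundary. Then $\EE\,h(\rho)^2\le C$.
\end{lem}

\begin{lem}[Long tori and cylinders]\label{lem:mult}
\textup{(a)} We have $\PP(\cA)\ge c$. On a torus, for fixed even $n$, the event that the horizontal and vertical periods are $0$ and $2n$ has probability at least $c$.

\textup{(b)} Uniformly in $M_1,M_2\ge\eps L$,
\[
\log\Zsp(\TT_{L,M_1+M_2})=\log\Zsp(\TT_{L,M_1})+\log\Zsp(\TT_{L,M_2})+O(e^{-c\min(M_1,M_2)/L}).
\]

\textup{(c)} Uniformly in $L_1,L_2\ge\eps M$,
\[
\log Z(\Cyl_{L_1+L_2,M})=\log Z(\Cyl_{L_1,M})+\log Z(\Cyl_{L_2,M})+O(e^{-c\min(L_1,L_2)/M}).
\]
\end{lem}

Let $\mu$ be the limit of $\PP$ on large squares, which exists by monotonicity (Section~\ref{sec:lemmas}). It is invariant under the symmetries of $\LL$, and $\omega^*$ has no infinite cluster. On a large torus, a barrier surrounds any fixed box with high probability. Hence $\mu$ is also the plane state obtained from balanced tori, to which the following theorem refers.

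\begin{thm}[\cite{DKLM} for $\cc\ge\sqrt3$, \cite{OAI1} in general]\label{thm:plane}
For smooth compactly supported $\rho_j$ of mean zero, the variables $h(\rho_j)$ converge jointly under $\mu$ to centred Gaussian variables with covariances
\[
-\frac{2}{\pi g}\iint\rho_i(x)\rho_j(y)\,\frac{\log|x-y|}{2\pi}\,dx\,dy .
\]
\end{thm}

\section{Determinants and the free field in the continuum}

The constant term of the small-time expansion of the heat trace of $\Omega$ is $C_\Omega$, see \cite{Che,IK}. Therefore
\begin{equation}\label{eq:scale}
\cZ(\Omega_N)=N^{C_\Omega}\cZ(\Omega).
\end{equation}
With $\eta$ the Dedekind function, we also have the classical formulae
\begin{equation}\label{eq:eta}
\cZ(\TT_{L,tL})=\sqrt{g/t}\;\eta(it)^{-2},\qquad\cZ(\Cyl_{L,M})=\eta(iL/2M)^{-1}.
\end{equation}

The \emph{free field} on $S$ is the Gaussian field with action $\frac{\pi g}4\int|\nabla h|^2$ and zero boundary values. Let $\mathfrak m_S$ be its law multiplied by $\cZ(S)$. On a closed surface, we give the additive constant half the Lebesgue measure.

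A \emph{piece} is a surface whose boundary is divided into a Dirichlet part and a \emph{cut}. Two pieces $O,R$ with the same cut can be glued into a surface $O\cup R$. Let $\langle x,\Lambda_Rx\rangle$ be the Dirichlet energy of the harmonic function on $R$ that equals $x$ on the cut and vanishes on the Dirichlet part. If $R_1$ and $R_2$ coincide near the cut, then $\Lambda_{R_2}-\Lambda_{R_1}$ is smoothing, and we put
\begin{equation}\label{eq:F}
F(x)=\Big(\frac{\det\Delta_{R_1}}{\det\Delta_{R_2}}\Big)^{1/2}\exp\Big(-\frac{\pi g}4\langle x,(\Lambda_{R_2}-\Lambda_{R_1})x\rangle\Big).
\end{equation}
These determinants have Dirichlet conditions on the cut too. The next lemma is a form of the gluing formula of Burghelea, Friedlander and Kappeler \cite{BFK}; its proof is recalled in Section~\ref{sec:lemmas}.

\begin{lem}\label{lem:bfk}
For every piece $O$, the measures $\mathfrak m_{O\cup R_2}$ and $F\,\mathfrak m_{O\cup R_1}$ agree on the field in $O$.
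\end{lem}

We also allow $O$ to be a cylinder that is glued along one of its circles with a shift of heights by $2n$. Then $O\cup R$ is a torus $\TT_{L,tL}$ with vertical period $2n$, and $\cZ$ is multiplied by $e^{-\pi gn^2/t}$. Only the zero Fourier mode is affected, and the lemma remains true by completing the square.

\section{The scaling limit of the height function}

The goal of this section is to carry Theorem~\ref{thm:plane} over from the plane to surfaces. Let $Q$ be an open square in the flat interior of the limiting surface, with sides parallel to the edges of $\LL$. For $f\in C_c^\infty(Q)$, put
\[
X=e^{ih(\Delta f)}-e^{-\|\nabla f\|^2/\pi g}.
\]

\begin{prop}\label{prop:markov}
We have $\EE[XG]\to0$, uniformly over all functions $G$ of the spins and colours outside $Q$ with $|G|\le1$.
\end{prop}

The point is that $G$ may depend on microscopic information. We first treat the plane, with $G$ replaced by a product of four separated factors. We use coordinates along $\LL$, scaled so that $\operatorname{supp}f\subset(-1,1)^2$ and $[-1,1]^2\subset Q$.

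An \emph{insertion} $Y$ is a function of finitely many spins, edges and colours, together with a finite set of odd diagonals on which the constraint of equal colours is dropped. Let $\langle Y\rangle$ be the limit, over large squares, of the modified total weight divided by the unmodified one. For the insertions below, summing over the colours writes $\langle Y\rangle$ as the $\mu$-expectation of a bounded function of $(\sigma,\omega)$, so the limit exists.

\begin{lem}\label{lem:slide}
Fix $\eps'>0$. Let $Y_1,\dots,Y_4$ be non-negative insertions, depending on $N$, supported in $[-1,1]\times[1+\eps',2]$ and its three rotations. Suppose that $\langle\cdot\rangle\le C(d)$ for every product of at most eight translated or reflected copies of the $Y_j$ whose rectangles are at mutual distance at least $d$. Then $\langle XY_1Y_2Y_3Y_4\rangle\to0$.
\end{lem}

\begin{proof}
Let $\theta$ be the reflection in a line through even vertices, along the edges or along the diagonals of the squares. The form $\langle\theta\bar Y\cdot Y'\rangle$, on insertions supported strictly on one side, is non-negative. Indeed, in the first case the two sides are independent mirror images given the spins and colours on the line. In the second case, given $(\sigma,\omega)$ on the line, they interact only through factors $\mathbf 1\{s(v)=s(\theta v)\}$, which are positive definite.

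Let $\tau$ be a lattice translation perpendicular to the line and away from it. It is symmetric for this form, and it is a contraction because $\langle\theta\bar Y\cdot\tau^kY\rangle$ is bounded in $k$. So, for $Y$ and $Y'$ on opposite sides,
\begin{equation}\label{eq:spectral}
\langle Y\cdot\tau^{2k}Y'\rangle=\int_0^1x^k\,m(dx),\qquad |m|([0,1])\le\|Y\|\,\|Y'\|,
\end{equation}
where the norms are those of the form.

Call a placement of the four rectangles \emph{null} if the correlation of $X$ with the translated $Y_j$ tends to zero along every lattice approximation of the placement. By Theorem~\ref{thm:plane}, $\|X\|\to0$ for any line that avoids $\operatorname{supp}f$. So every placement with four separated rectangles strictly above $\operatorname{supp}f$ is null.

Suppose that one rectangle lies strictly beyond the others, and beyond $\operatorname{supp}f$, in one of the eight directions $e$. Move it by $te$. By \eqref{eq:spectral} and the hypothesis, the correlation extends to a holomorphic function of $t$ in a half-plane $\operatorname{Re}t>-t_0$, bounded uniformly in $N$. By Vitali's theorem, if the placements are null for an open interval of $t>0$, then so is the placement with $t=0$. Thus the property of having a neighbourhood of null placements propagates backwards along such moves.

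It remains to bring all the rectangles above $\operatorname{supp}f$ by such moves. Move the left one in the directions $(-1,0)$ and then $(-1,1)$. Move the right one in the directions $(1,0)$ and then $(1,1)$. Move the bottom one in the directions $(0,-1)$, $(1,-1)$, $(1,0)$, $(1,1)$. If each move is much longer than all the previous ones, the moving rectangle is extreme in its next direction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:markov}]
For small $\eps$, let $\Gamma\subset\LL$ be the boundary of the cross
\[
\big([-1,1]\times[-1-\eps,1+\eps]\big)\cup\big([-1-\eps,1+\eps]\times[-1,1]\big).
\]
Let $I_1=[-1+\eps,1-\eps]\times\{1+\eps\}$, let $U_1$ be its $\eps/2$-neighbourhood in the maximum norm, and let $I_j,U_j$ be their rotations. Put $I=\bigcup I_j$, $U=\bigcup U_j$ and $E=\Gamma\setminus I$. The set $E$ lies within distance $\eps$ of the points $(\pm1,\pm1)$. By Corollary~\ref{cor:pert}, $\EE[XG]=\EE[XG\,|\,E]+O(\eps^a)$. So it suffices to show that $\EE[XG\,|\,E]\to0$ for fixed $\eps$.

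\emph{Step 1: boundary data.} Let $\xi=(\xi_j)$ be the configuration $(\sigma,\omega)$ on $U$. Let $\omega^\circ$ be $\omega^*$ with the edges crossing $I$ deleted. Call a cluster of $\omega^\circ|_U$ \emph{long} if it joins $I$ to $\partial U$. Let $J=J(\xi)$ be the number of long clusters, and let $\mathbf s$ list the colours of those inside $\Gamma$. By Lemma~\ref{lem:cross}, $J$ is tight under $\PP(\,\cdot\,|E)$.

Given $E$, $\xi$ and $\mathbf s$, the part of the configuration that determines $X$ is independent of the outside of $\Gamma$. Let $x(\xi,\mathbf s)$ be the conditional mean of $X$. It does not depend on the surface, nor on whether the constraints across $I$ are present. It suffices to show that, for each $J_0$,
\begin{equation}\label{eq:goal}
\max_{\xi:\,J\le J_0}\ \max_{\mathbf s}\ \PP(\mathbf s\,|\,\xi,E)\,|x(\xi,\mathbf s)|\to0 .
\end{equation}

Let $b_j(\xi_j)$ be the increase in the number of clusters of $\omega^*|_{U_j}$ caused by the deletion, and put $b=\sum b_j$. Connections outside $U$ affect this increase only through the long clusters, so
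\begin{equation}\label{eq:rank}
b-J\le k(\omega^\circ)-k(\omega^*)\le b .
\end{equation}
Colour the clusters of $\omega^\circ$ independently, and define a function of $(\sigma,\omega)$ by
\[
\Theta[X]=2^{k(\omega^\circ)-k(\omega^*)-b}\cdot\big(\text{mean over these colours of }X\,\mathbf 1_{\mathbf s}\big).
\]
Then $|\Theta[X]|\le2$ and $\mu[\Theta[X]\,|\,\xi,E]=x(\xi,\mathbf s)\,\mu[\Theta[1]\,|\,\xi,E]$.

Let $\cE$ be the event that $\mathbf s$ is compatible with the connections of $\omega^\circ$ inside $\Gamma$. On $\cE$ we have $\Theta[1]\ge4^{-J}$. By \eqref{eq:rank}, the conditional laws of $(\sigma,\omega)$ inside $\Gamma$ under $\PP$ and under $\mu$ agree up to a factor $C^J$. Hence
\begin{equation}\label{eq:toplane}
\PP(\mathbf s\,|\,\xi,E)\,|x(\xi,\mathbf s)|\le\PP(\cE\,|\,\xi,E)\,|x(\xi,\mathbf s)|\le C^J\big|\mu[\Theta[X]\,|\,\xi,E]\big| .
\end{equation}

\emph{Step 2: opening the contour.} Remove from $E$ the edges within distance $\eps'\ll\eps$ of $(\pm1,\pm1)$, and call the result $E'$. A barrier around one of these points blocks $\omega^\circ$, so Corollary~\ref{cor:pert} applies to $\Theta[X]$. Replacing $E$ by $E'$ on the right of \eqref{eq:toplane} therefore costs $C^JO((\eps'/\eps)^a)$.

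Now $E'$ splits into four parts $E'_j$, and $U_j\cup E_j'$ lies in the $j$-th rectangle of Lemma~\ref{lem:slide}. Let $Y_j$ be the insertion that drops the constraints across $I_j$, imposes $\xi_j$, the positivity of $E'_j$ and the relevant colours of $\mathbf s$, and divides by $2^{b_j}\mu(\xi_j,\,E_j'\text{ positive})$. The upper bound in \eqref{eq:rank} holds for any family of disjoint copies. Together with Lemma~\ref{lem:mix}, it gives the hypothesis of Lemma~\ref{lem:slide}, uniformly in $\xi$ and $\mathbf s$. By Lemma~\ref{lem:mix} again,
\[
\big|\mu[\Theta[X]\,|\,\xi,E']\big|\le C(\eps')\,|\langle XY_1Y_2Y_3Y_4\rangle|\to0 .
\]
Letting $N\to\infty$ and then $\eps'\to0$ proves \eqref{eq:goal}.
\end{proof}

\begin{thm}\label{thm:gff}
Let $S$ be a torus, or a surface with boundary and without cone points. Under $\PP(\,\cdot\,|\cA)$, the variables $h(\rho)$ converge jointly to those of the free field. Here $\rho$ is smooth and supported in the interior, and has mean zero on a torus. On a torus the same holds, after subtracting a linear function, if we condition on the periods $0$ and $2n$ with $n$ even.
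\end{thm}

\begin{proof}
The conditioning event has probability at least $c$, and it is determined outside any small square $Q$. So Proposition~\ref{prop:markov} holds for the conditioned measure. By Lemma~\ref{lem:mom} we may pass to a subsequential limit.

Fix a smooth subdomain $S'$ compactly contained in the interior, or the whole torus, and put $[f]=h(\Delta f)$ for $f\in C_c^\infty(S')$. If $f$ is supported in a small square $Q$, then $[f]$ is Gaussian with variance $\frac2{\pi g}\|\nabla f\|^2$. It is independent of all $[f']$ with $f'$ harmonic near $\overline Q$. By a partition of unity, $[\,\cdot\,]$ extends to $H^1_0(S')$, continuously in probability.

For $\overline Q\subset S'$, the orthogonal complement of $H^1_0(Q)$ consists of the functions harmonic in $Q$. By dilation and mollification, those harmonic near $\overline Q$ are dense in it. Hence
\[
f\mapsto e^{\|\nabla f\|^2/\pi g}\,\EE\,e^{i[f]}
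\]
is invariant under adding elements of $H_0^1(Q)$. These spaces span a dense subspace, so the function equals $1$. This finishes the proof for the torus.

Suppose that there is a boundary, and let $u=\Delta_S^{-1}\rho$. Let $\chi_r$ be a cutoff that vanishes within distance $r$ of the boundary and equals $1$ beyond distance $2r$. Then
\[
h(\rho)=[\chi_ru]+h(\rho_r),\qquad\rho_r=\Delta((1-\chi_r)u).
\]
Since $\chi_ru\to u$ in $H_0^1$, it suffices to show that $h(\rho_r)\to0$ in probability as $N\to\infty$ and then $r\to0$. We may do so under $\PP$, counting $h$ from the nearby boundary.

Cover the support of $\rho_r$ by balls of radius $r$, and write $h(\rho_r)=\sum m_jX_j$, where each $X_j$ is as in Lemma~\ref{lem:mom}. The function $u$ is harmonic near the boundary and vanishes on it. So we may take $0\le m_j\le Cr(r+d_j)^{\beta-1}$, where $d_j$ is the distance to the nearest corner, capped at $1$, and $\beta>0$. Thus $\sum m_j$ is bounded, and its part in any ball of radius $4\sqrt r$ tends to zero.

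Let $\cE_j$ be the event that a barrier of diameter at most $\sqrt r$, with ends on the boundary, cuts off the $j$-th ball. Its probability is $1-O(r^a)$, so $\sum m_j\EE|X_j|\mathbf 1_{\cE_j^c}\to0$. Given $(\sigma,\omega)$, the variables $X_j\mathbf 1_{\cE_j}$ are centred, and those at distance more than $4\sqrt r$ depend on different colours. So the second moment of $\sum m_jX_j\mathbf 1_{\cE_j}$ tends to zero.
\end{proof}

\section{The key formula}

With $A$ as in \eqref{eq:A} below, define
\[
W(S)=Z(S)\,e^{-A|S|}/\cZ(S).
\]
In this section, pieces have no cone points, and they are products near the cut. There are two cases.
\begin{itemize}
\item The cut consists of straight segments that meet the Dirichlet boundary at right angles, and every component of every piece has some Dirichlet boundary.
\item The cut consists of two circles and $R,R_1,R_2$ are cylinders. The piece $O$ is either a cylinder, possibly glued with a shift $2n\in4\Z$, or a pair of cylinders with one Dirichlet end each.
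\end{itemize}
For heights $x$ on the cut, let $v_R(x)$ be $e^{-A|R|}$ times the total weight of the height functions on $R$ that extend $x$. Then
\[
\langle v_O,v_R\rangle=W(O\cup R)\,\cZ(O\cup R)
\]
in $\ell^2$. In the second case, $\ell^2$ is taken over $x$ with zero horizontal period, modulo a common even shift. If $O$ has a Dirichlet boundary in that case, we sum $v_O$ over these shifts. We write $\bar R$ for the mirror image of $R$.

\begin{lem}\label{lem:norm}
In both cases, $\|v_O\|\,\|v_R\|\le C\langle v_O,v_R\rangle$.
\end{lem}

The proof is in Section~\ref{sec:lemmas}. The next proposition says that $W$ is reflection positive, and draws a conclusion from the case of equality.

\begin{prop}\label{prop:key}
Put $W_{ij}=W(R_i\cup\bar R_j)$.

\textup{(a)} We have $W_{12}^2\le(1+o(1))W_{11}W_{22}$.

\textup{(b)} If $W_{12}^2\sim W_{11}W_{22}$, then for every $O$,
\[
\frac{W(O\cup R_2)}{W(O\cup R_1)}\sim\frac{W_{12}}{W_{11}}.
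\]
\end{prop}

\begin{proof}
Let $F$ be as in \eqref{eq:F}, and put $\cZ_{22}=\cZ(R_2\cup\bar R_2)$. By Lemma~\ref{lem:bfk}, the free field mean of $F$ on $O\cup R_1$ is $\cZ(O\cup R_2)/\cZ(O\cup R_1)$. This includes the case $O=\bar R_2$. Applying the lemma twice, the mean of $F^2$ on $R_1\cup\bar R_1$ is $\cZ_{22}/\cZ(R_1\cup\bar R_1)$.

After rescaling by $N$, the function $F$ is a constant times a function that converges along with the shapes of the pieces. Fix $\delta>0$. Truncate this function, and replace the values on the cut by finitely many averages $h(\rho)$ over the interior of $R_1$. Restoring the constant, we obtain a bounded continuous function $\tilde F$ of these averages that reproduces the three means up to factors $1+O(\delta)$. In the last mean, $F^2$ is replaced by the product of $\tilde F$ and its mirror image.

Let $v$ be the vector $v_{R_1}$ with $\tilde F$ inserted in the sum over height functions. By Theorem~\ref{thm:gff}, for large $N$ and up to factors $1+O(\delta)$,
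\begin{equation}\label{eq:key}
\begin{gathered}
\|v\|^2=W_{11}\cZ_{22},\qquad\langle v,v_{R_2}\rangle=W_{12}\cZ_{22},\qquad\|v_{R_2}\|^2=W_{22}\cZ_{22},\\
\langle v_O,v\rangle=W(O\cup R_1)\,\cZ(O\cup R_2).
\end{gathered}
\end{equation}
Part (a) is now the Cauchy--Schwarz inequality. Under the hypothesis of (b), the first line gives
\[
\|v_{R_2}-(W_{12}/W_{11})v\|^2=O(\delta)\|v_{R_2}\|^2 .
\]
Take the scalar product with $v_O$, use Lemma~\ref{lem:norm} and the second line of \eqref{eq:key}, and let $\delta\to0$.
\end{proof}

\section{Explicit computation of the leading eigenvalue}

Write $\cc=2\cos(\gamma/2)$ with $0\le\gamma\le2\pi/3$, and put
\[
\theta_\beta(x)=2\arctan\Big(\cot\beta\,\tanh\frac{\gamma x}\pi\Big),\qquad
\mathsf F(x)=\frac12\log\Big(1+\frac{\sin^2\gamma}{\sinh^2(\gamma x/\pi)}\Big).
\]
For $\gamma=0$, the functions $\theta_{\gamma/2}$, $\theta_\gamma$, $\mathsf F$ and $G$ below are defined as limits. Let $\lambda(L)$ be the largest eigenvalue of the transfer matrix on balanced rows of length $L=2n$, with $n$ even.

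We use the following theorem of Yang and Yang \cite{YY}, together with the Bethe formula for the eigenvalue; see \cite[Section~1.3]{DKKMT}. There are real numbers $x_1<\dots<x_n$, symmetric about $0$, such that the function
\[
z(x)=L\theta_{\gamma/2}(x)-\sum_k\theta_\gamma(x-x_k)
\]
satisfies $z(x_j)=\pi(2j-n-1)$, and $\log\lambda(L)=\log2+\sum_j\mathsf F(x_j)$. Lieb's free energy \cite{Lieb} is
\begin{equation}\label{eq:A}
A=\frac1{2\pi}\int_{\mathbb R}\mathsf F(x)\sech x\,dx .
\end{equation}

\begin{prop}\label{prop:bethe}
As $L\to\infty$ along multiples of $4$, $\log\lambda(L)=AL+\dfrac{\pi}{6L}+o(1/L)$.
\end{prop}

The proof is a real-variable version of the computation with non-linear integral equations in \cite{KBP,DdV}. That method was made rigorous away from balanced rows in \cite{Koz}.

\begin{proof}
Put $q(x)=z(x)-\pi\sum_k\operatorname{sgn}(x-x_k)$. This function is odd, jumps from $\pi$ to $-\pi$ at each $x_j$, tends to zero at infinity, and lies in $L^2$. With $K=\theta_\gamma'/2\pi$, the definition of $z$ reads $z+K*z=L\theta_{\gamma/2}+K*q$. The Fourier transform solves this equation:
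\begin{equation}\label{eq:nlie}
z=L\gd+\varphi,\qquad\varphi=G*q,\qquad
\widehat G(k)=\frac{\sinh\frac{\pi(\pi-2\gamma)k}{2\gamma}}{2\sinh\frac{\pi(\pi-\gamma)k}{2\gamma}\cosh\frac{\pi k}2},
\end{equation}
where $\gd x=\int_0^x\sech$. Since $|\pi-2\gamma|\le\pi-\gamma$, the function $G$ is the convolution of $\frac1{2\pi}\sech$ with a measure of constant sign and mass at most $1$. So $G$ has constant sign and $\|G\|_1\le\frac12$. Its derivatives are integrable, and $\int|xG'(x)|\,dx<\infty$.

The Fourier transform also gives $\mathsf F-G*\mathsf F=\log\coth(|x|/2)$. Substituting $2\pi\sum\delta_{x_j}=dz-dq$ and integrating by parts, we obtain
\begin{equation}\label{eq:exact}
\log\lambda(L)=AL+\log2-\frac1\pi\int_0^\infty\frac{q(x)}{\sinh x}\,dx .
\end{equation}

\emph{Step 1: $q$ is bounded uniformly in $L$.} Suppose that $m=\sup|q|$ is large, so that $G\not\equiv0$. We have $|\varphi|\le m/2$ and $|\varphi'|\le Cm$. Take $x$ with $q(x)\le-m+1$. To the left of $x_1$ we have $q\ge\varphi\ge-m/2$, so there is a last root $x_j<x$. On $(x_j,x]$,
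\[
q(y)=-\pi+L(\gd y-\gd x_j)+\varphi(y)-\varphi(x_j).
\]
Taking $y=x$ gives
\[
\varphi(x_j)\ge m/2-5,\qquad\varphi(x)\le-m/2+5,\qquad L(\gd x-\gd x_j)\le5 .
\]
It follows that $x-x_j\ge c$. It also follows that $q\le m/2$ on an interval of length $c$ to the right of $x_j$, and $q\le0$ on an interval of length $c$ to the left of $x$. If $G>0$, the first fact gives $\varphi(x_j)\le m/2-cm$. If $G<0$, the second gives $\varphi(x)\ge-m/2+cm$. Either is a contradiction.

Thus $\varphi$ and its derivatives are bounded. For $|x|\le\frac12\log L$ we get $z'\ge\frac L2\sech x$. For $|x|\le x_*:=\frac25\log L$, the value $q(x)$ is the representative of $z(x)$ modulo $2\pi$ in $(-\pi,\pi)$. In particular, $q\to0$ and $q^2/2\to\pi^2/6$ weakly on compact sets.

\emph{Step 2: the main term.} Let $\chi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. By \eqref{eq:nlie},
\[
L\int\chi q\sech=\int\chi qz'-\int\chi q\,(G'*q).
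\]
The function $q^2/2$ is continuous, with derivative $qz'$. So the first term equals $-\int\chi'q^2/2$, which tends to $-\pi^2/6$. Since $G'$ is odd, the second integral equals
\[
\frac12\iint(\chi(x)-\chi(y))\,G'(x-y)\,q(x)q(y)\,dx\,dy .
\]
This tends to zero, because the kernel is integrable on $\mathbb R^2$ and $q\to0$ weakly.

\emph{Step 3: the remainder.} On $(0,\infty)$, write
\[
\frac1{\sinh x}=\chi\sech x+(1-\chi)\frac{z'}z+w_L(x).
\]
In the middle term, change the variable to $y=z(x)$. The integral of the sawtooth function against $dy/y$ over $(0,\infty)$ is $\pi\log2$. The cutoff acts only at $y\ge cL$, so two integrations by parts give $\int(1-\chi)qz'/z=\pi\log2+O(L^{-2})$.

The function $w_L$ vanishes at $0$, converges in $C^1$ on compact sets, and is $O(e^{-3x})$ together with its derivative. The range $x>x_*$ contributes $O(L^{-6/5})$ to $\int qw_L$. On $[0,x_*]$, integrate by parts, using the periodic primitive $P$ of the sawtooth function that has mean zero. The boundary term is $o(1/L)$, and what remains is $-\int P(z)(w_L/z')'$. Here $L(w_L/z')'$ converges locally uniformly and is $O(e^{-2x})$, while $P(z)\to0$ weakly. So $\int qw_L=o(1/L)$.

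Altogether, the integral in \eqref{eq:exact} equals $\pi\log2-\pi^2/6L+o(1/L)$.
\end{proof}

\section{Tori, cylinders and strips}

\begin{prop}\label{prop:torus}
If $L$ and $M$ are of order $N$, then $W(\TT_{L,M})\to1$.
\end{prop}

\begin{proof}
\emph{Step 1: monotonicity.} Let $4\,|\,L$. By Lemma~\ref{lem:mult}(b), $\log\Zsp(\TT_{L,M})=Me(L)+O(1)$ for some $e(L)$, uniformly in $M\ge\eps L$. As $M\to\infty$, the horizontal period vanishes with probability tending to one. Among the at most $M+1$ vertical periods, zero has the largest weight, by Cauchy--Schwarz. H\llap{}ence $e(L)=\log\lambda(L)$, and Proposition~\ref{prop:bethe} gives
\begin{equation}\label{eq:Zsp}
\log\Zsp(\TT_{L,M})=ALM+\big(\tfrac\pi6+o(1)\big)\tfrac ML+O(1).
\end{equation}

By Cauchy--Schwarz, $\log Z(\TT_{L,M})$ is convex in $M$ along even integers, and likewise in $L$. With \eqref{eq:Zsp} and Lemma~\ref{lem:mult}(a), this shows that $\log W(\TT_{L,M})$ is locally bounded and equicontinuous in $(L/N,M/N)$. Let $u(s,t)$ be a subsequential limit.

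The function $u$ is symmetric, and it is convex in $t$ by Proposition~\ref{prop:key}(a). By \eqref{eq:eta} and \eqref{eq:Zsp}, $u(s,t)\le C+\frac12\log(t/s)$ for $t\ge s$. So $u$ is non-increasing in $t$, and by symmetry also in $s$.

\emph{Step 2: if $u(1,t)=\log\omega_0$ for all $t\ge1$, then $\omega_0=1$.} Work along the subsequence, with $L\sim N$ and $M\sim tL$. Let $Z_n$ be the partition function with periods $0$ and $2n$, for $n$ even. The hypothesis of Proposition~\ref{prop:key}(b) holds for cylinders of height at least $L/2$. Taking for $O$ a cylinder with a shift, and passing to a further subsequence, we find
\[
Z_ne^{-ALM}\to\omega_n\sqrt{g/t}\;e^{-\pi gn^2/t}\,\eta(it)^{-2},\qquad t\ge2,
\]
with $\omega_n$ independent of $t$.

By Lemma~\ref{lem:rsw}, outside an event of probability $O(e^{-ct})$ the torus has at least $ct$ horizontal circuits that are alternately positive and negative. In that case the horizontal period vanishes, and by (RW) half the vertical period is a simple random walk with at least $ct$ steps. By \eqref{eq:Zsp}, $\PP(\cA)\ge ct^{-1/2}$. So $Z_n/Z_0$ is close to $1$ for large $t$, which gives $\omega_n=\omega_0$.

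For fixed $t$ the periods are tight, by Lemma~\ref{lem:cross}. Summing over even $n$, we get
\[
\lim\Zsp(\TT_{L,M})e^{-ALM}=2\omega_0\sum_{n\text{ even}}\sqrt{g/t}\;e^{-\pi gn^2/t}\,\eta(it)^{-2}\big(1+O(e^{-ct})\big).
\]
As $t\to\infty$, this is asymptotic to $\omega_0e^{\pi t/6}$. Comparing $t$ with $2t$ in Lemma~\ref{lem:mult}(b) gives $\omega_0=\omega_0^2$.

\emph{Step 3.} Let $u^*$ and $u_*$ be the upper and lower limits of $\log W(\TT_{N,N})$. Every subsequential limit satisfies $u_*\le u(s,s)\le u^*$ for all $s$.

Choose a subsequence with $u(1,1)=u^*$. For $t\le1$ we have $u^*\le u(1,t)\le u(t,t)\le u^*$. So the convex non-increasing function $u(1,\cdot)$ is constant on $(0,1]$, hence everywhere, and $u^*=0$ by Step~2.

Choose instead a subsequence with $u(1,1)=u_*$. For $t\ge1$ we have $u_*\ge u(1,t)\ge u(t,t)\ge u_*$, and $u_*=0$ by Step~2. Thus every subsequential limit vanishes on the diagonal, and by monotonicity it vanishes everywhere.
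\end{proof}

\begin{prop}\label{prop:cyl}
There is a constant $B$ such that $\log W(\Cyl_{L,M})=2BL+o(1)$ whenever $L$ and $M$ are of order $N$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:key}(b) with $R_1,R_2$ two cylinders, and with $O$ a pair of cylinders with one Dirichlet end each. Its hypothesis holds by Proposition~\ref{prop:torus}. We conclude that $\log W(\Cyl_{L,M})=y(L)+o(1)$, where $y(L)=\log W(\Cyl_{L,L})$.

Let $L_1,L_2$ be of order $N$, and take $M\sim\delta N$. By Lemma~\ref{lem:mult}(c) and \eqref{eq:eta},
\[
y(L_1+L_2)-y(L_1)-y(L_2)=O(e^{-c/\delta})+o(1).
\]
Since $\delta$ is arbitrary, the left side is $o(1)$. Hence $\bar y(L)=\lim_k2^{-k}y(2^kL)$ exists, equals $y(L)+o(1)$, and is additive. So $\bar y(L)=2BL$.
\end{proof}

Put $\hW(S)=W(S)e^{-B|\partial S|}$, and let $\kappa_N$ be the value of $\hW$ on the $N\times N$ square. Boundary length is additive under gluing, so Proposition~\ref{prop:key} holds for $\hW$ too. A \emph{strip} in $S$ is a rectangle with two opposite sides on $\partial S$, which can be prolonged a little beyond its other two sides. Its dimensions are of order $N$.

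\begin{cor}\label{cor:cut}
Let $S$ be a surface with boundary and without cone points.

\textup{(a)} Changing the length of a strip, within order $N$, multiplies $\hW(S)$ by $1+o(1)$.

\textup{(b)} Cutting a strip across, with Dirichlet conditions on both new sides, multiplies $\hW(S)$ by $(1+o(1))\kappa_N$.
\end{cor}

\begin{proof}
For (a), let $R_1$ and $R_2$ be the two strips. All the surfaces $R_i\cup\bar R_j$ are cylinders, so $\hW_{ij}\to1$, and Proposition~\ref{prop:key}(b) applies. In particular, $\hW\sim\kappa_N$ on every rectangle with sides of order $N$.

For (b), let $R_1$ be the strip and $R_2$ the strip cut in two. The three glued surfaces are a cylinder, a rectangle, and a pair of rectangles. So $\hW_{11}\to1$, $\hW_{12}\sim\kappa_N$ and $\hW_{22}\sim\kappa_N^2$, and Proposition~\ref{prop:key}(b) applies again.
\end{proof}

\section{Local contributions}

We now compare a surface, which may have cone points, with the same surface with small holes. The \emph{type} of a vertex records the number of squares around it and whether it is on the boundary. Let $r\sim\eps N$ and $R\sim N/8$ be even integers. We write $\err$ for any quantity that tends to zero as $N\to\infty$ and then $\eps\to0$.

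\begin{prop}\label{prop:holes}
There are numbers $\varrho_p$, depending only on $r$, $R$ and the type of $p$, and a number $\varrho_0$, depending only on $r$ and $R$, with the following properties.

\textup{(a)} Let $S$ be connected with boundary. Let $p_1,\dots,p_m$ be vertices with disjoint balls $\cB_R(p_j)$, which contain no singularity other than $p_j$ and meet $\partial S$ only if $p_j\in\partial S$. Then, for $H=\bigcup\cB_r(p_j)$,
\[
\log\hW(S)=\log\hW(S\setminus H)+\sum_j\varrho_{p_j}+\err .
\]

\textup{(b)} Let $S$ be connected and closed, and let $\cB_R(p)$ be flat. Then
\[
\log\hW(S)=\log\hW(S\setminus\cB_r(p))+\varrho_0+\err .
\]
\end{prop}

\begin{proof}
Call a factor \emph{local} if it is a product over the holes of numbers that depend only on $r$, $R$ and the type. Area and boundary length contribute local factors, so we treat $\cZ$ and $Z$ in turn.

\emph{The continuum.} Apply Lemma~\ref{lem:bfk} with $R_1=\bigcup\cB_R(p_j)$ and $R_2=R_1\setminus H$. The ratio of determinants in \eqref{eq:F} is local. Let $\tilde x$ be the harmonic extension of $x$ to $R_1$. The quadratic form in \eqref{eq:F} is the least energy $\mathsf E(\tilde x)$ of a function that equals $\tilde x$ on $H$ and vanishes on $\partial R_1$. Points have zero capacity, so $\mathsf E(\tilde x)\to0$ as $\eps\to0$. In case (a), dominated convergence shows that $\cZ(S\setminus H)/\cZ(S)$ is a local factor times $1+\err$.

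In case (b), we first integrate over the additive constant. This gives a constant multiple of $\mathsf E(1)^{-1/2}$, which is local, times $\exp(-\frac{\pi g}4\min_b\mathsf E(\tilde x+b))$. The last factor again tends to $1$.

\emph{The lattice.} Let $E$ be the set of even diagonals in $H$. The odd vertices inside $H$ have free colours when $E$ is positive. So, up to a local factor, $Z(S\setminus H)/Z(S)$ equals
\[
\frac{\PP(E\text{ positive})\ \PP(\cA,\ h=0\text{ on the holes}\,|\,E)}{\PP(\cA)} .
\]
In case (b) the condition on $h$ is absent. By Lemma~\ref{lem:mix} and Corollary~\ref{cor:pert}, $\PP(E\text{ positive})$ is a local factor times $1+\err$, and $\PP(\cA|E)=\PP(\cA)+\err$. This proves (b).

In case (a), the height vanishes automatically on the holes that touch the boundary. Suppose that $p_1,\dots,p_n$ are the interior points, and put $\ell=\log(1/\eps)$. We work under $\PP(\,\cdot\,|E)$. Let $\Gamma_j$ be the outermost positive circuit around $p_j$ in $\cB_R(p_j)$, and let $2b_j$ be its height on $\cA$. Let $k_j$ be the number of changes of spin along the nested clusters between $\Gamma_j$ and the hole. By (RW),
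\[
\PP(\cA,\ h=0\text{ on the holes}\,|\,E)=\EE\Big[\mathbf 1_\cA\prod_{j\le n}\pi_{k_j}(b_j)\,\Big|\,E\Big],
\]
where $\pi_k$ is the law of the simple random walk at time $k$. Both $k_j$ and $b_j$ are even.

Let $k_j'$ count only the clusters contained in the ball of radius $e^{-\sqrt\ell}N$. We have the following estimates.
\begin{itemize}
\item By Lemma~\ref{lem:rsw} in dyadic annuli, $k_j\ge k_j'\ge c\ell$ outside an event of probability $O(\eps^c)$.
\item By Lemma~\ref{lem:cross} in dyadic annuli, $k_j'$ has mean $O(\ell)$ and $k_j-k_j'$ has mean $O(\sqrt\ell)$.
\item By the same two lemmas, $b_j$ is tight.
\end{itemize}
Hence $\sqrt\ell\,\pi_{k_j}(b_j)$ is bounded outside an event of probability $O(\eps^c)$, which is negligible compared with any power of $\ell$. Its difference from $(2\ell/\pi k_j')^{1/2}$ tends to zero in probability.

By Lemma~\ref{lem:mix} and Corollary~\ref{cor:pert}, the $k_j'$ are asymptotically independent of each other and of $\cA$, with laws that depend only on $r$, $R$ and the type. So the last display equals
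\[
\ell^{-n/2}\Big(\PP(\cA)\prod_{j\le n}m_j+\err\Big),
\]
where $m_j$ is the mean of $\min\{C,(2\ell/\pi k_j')^{1/2}\}$ under that law. Since $m_j\ge c$ and $\PP(\cA)\ge c$, this proves (a).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

By \eqref{eq:scale}, the expansion \eqref{eq:main} is the statement that $\log\hW(\Omega_N)=\sum_pD_p(N)+o(1)$.

Suppose first that $\Omega$ has a boundary, and let $N'\in[N,2N]$ be even. Remove from $\Omega_{N'}$ the balls $\cB_r(v)$ around all the vertices $v$ of $\Omega$, regular or not. The remaining surface has no cone points, and each interior edge of $\Omega$ runs across the middle of a strip between two holes.

Cut all these strips. Each square of $\Omega$ becomes a copy of the same cross-shaped polygon $P$, an $N'\times N'$ square without its four $r\times r$ corners. By Corollary~\ref{cor:cut}(b) and Proposition~\ref{prop:holes}(a),
\[
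\log\hW(\Omega_{N'})=\#\{\text{squares}\}\log\hW(P)-\#\{\text{interior edges}\}\log\kappa_N+\sum_v\varrho_v+\err,
\]
where the squares and edges are those of $\Omega$. By Corollary~\ref{cor:cut}(a), $\log\hW(P)$ does not depend on $N'$, up to $o(1)$. Share the term of each square equally among its four vertices, and that of each edge between its two ends. We obtain
\begin{equation}\label{eq:local}
\log\hW(\Omega_{N'})=\sum_vd_v+\err,
\end{equation}
where $d_v$ depends only on $N$, $\eps$ and the type of $v$, and the error is uniform in $N'$.

Apply \eqref{eq:local} to the cylinders made of one and of two squares. By Proposition~\ref{prop:cyl}, $d_v=\err$ for regular boundary vertices and for regular interior vertices.

We now define the $D_p$ by means of model surfaces. For a corner of angle $\pi/2$, put $D_p(N)=\frac14\log\kappa_N$. For any other singularity $p$, let $\Omega^p$ be the surface made of the squares around $p$, glued only along the edges at $p$. Its other singularities are corners of angle $\pi/2$, say $n_p$ of them. Put
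\[
D_p(N)=\log\hW(\Omega^p_N)-\tfrac{n_p}4\log\kappa_N .
\]
Applying \eqref{eq:local} to the square and to $\Omega^p$ gives $D_p(N')=d_p+\err$, uniformly in $N'\in[N,2N]$. Therefore $D_p(N')-D_p(N)=\err$, and $\log\hW(\Omega_N)-\sum_pD_p(N)=\err$. Neither left side depends on $\eps$, so both are $o(1)$. This proves \eqref{eq:slow}, and \eqref{eq:main} for surfaces with boundary.

Now let $\Omega$ be closed. First remove a ball of radius about $\eps_0N$ near the centre of one of its squares, using Proposition~\ref{prop:holes}(b). Then argue as above, with $N'=N$. The only change is that one copy of $P$ has a hole. Hence
\[
\log\hW(\Omega_N)=d_0+\sum_pD_p(N)+\text{error},
\]
where $d_0$ is the same for all closed surfaces, and the error tends to zero as $N\to\infty$, $\eps\to0$ and $\eps_0\to0$, in this order. For the torus made of one square, the left side tends to zero by Proposition~\ref{prop:torus}. So $d_0$ can be absorbed in the error, and \eqref{eq:main} follows. \qed

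\section{Proof of the Lemmas}\label{sec:lemmas}

Order the configurations $(\sigma,\omega)$ so that raising spins, adding positive edges and removing negative edges are increasing operations. We first recall the monotonicity of $\nu$, cf.\ \cite{GL}:
\begin{quote}
For a configuration $\xi$ on a set $D$ of edges, $\nu(\,\cdot\,|\xi)$ is positively associated and stochastically increasing in $\xi$.
\end{quote}
To see this, let $V_\pm$ be the sets where $\sigma=\pm1$, and let $\xi^\pm$ be the positive and negative edges of $\xi$. By the Edwards--Sokal expansion, the weight of $\sigma$ is proportional to $\Psi(V_+,\xi^+)\Psi(V_-,\xi^-)$, where
\[
\Psi(V,\xi^\pm)=\sum_{\tau}\ \prod_{xy\subset V,\ xy\notin D}(\cc+\tau_x\tau_y)\prod_{xy\in\xi^\pm}(1+\tau_x\tau_y)
\]
and $\tau$ ranges over the $\pm1$-valued functions on the even vertices.

The ratio $\Psi(V\cup\{x\},\xi^\pm)/\Psi(V,\xi^\pm)$ is the mean of $\prod_{y\in V,\,y\sim x}(\cc+\tau_x\tau_y)$ in a ferromagnetic Ising model. By the Griffiths inequalities and $\cc\ge1$, it increases with $V$ and $\xi^\pm$. Holley's criterion gives the claim for $\sigma$. Given $\sigma$, the positive and the negative edges are independent FK--Ising configurations, each associated and increasing in $(V_\pm,\xi^\pm)$. The claim follows by conditioning on $\sigma$.

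\begin{proof}[Proof of Lemma~\ref{lem:rsw}]
We use \cite[Theorem~1.4]{DKMO}, which states the following. Let $1\le\cc\le2$, let $k,l$ be fixed, and let $n$ be large. In a planar domain containing $(-2n,2n)^2$, with boundary heights at most $l$ in absolute value, there is a circuit with $h\ge k$ in $(-2n,2n)^2$ around $(-n,n)^2$ with probability at least $c(k,l)$.

Take a box of side $6n$ whose outside is negative. This is the model with even boundary heights $2$ and odd boundary heights in $\{1,3\}$. If there is a circuit with $h\ge5$, then the odd heights $3$ and $5$ are separated by an open circuit at height $4$, which is positive. So a positive circuit surrounds the central third of the box with probability at least $c$. By monotonicity, this remains true under any conditioning outside the box and any positive conditioning inside it. The latter covers boxes that overlap the boundary of $S$.

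Cover the middle line of the tube by the central thirds of boundedly many small boxes. By association, all their circuits are present with probability at least $c$, and the outermost among them form a chain along the tube. Successive conditioning in dyadic annuli gives the second claim. Exchanging the signs gives the third.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mix}]
We suppress the conditioning on $E$. Let $\xi$ be a configuration on the region $D$ on one side of a tube, and let $\cE$ be an increasing event on the other side. Let $\delta<1$ bound the conditional probability that the tube contains no barrier. Then
\begin{equation}\label{eq:incr}
(1-\delta)\,\nu(\cE\,|\,D)\le\nu(\cE\,|\,\xi)\le\nu(\cE\,|\,D).
\end{equation}
The upper bound is monotonicity. For the lower bound, explore from $D$ up to the first barrier. Beyond it, the law is the same as if the whole explored region were positive, and this dominates $\nu(\,\cdot\,|D)$.

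For a general event $\cE$ in $U$, split $U^+\setminus U$ into an inner and an outer tube. Let $\Gamma$ be the outermost barrier in the outer tube, and let $D_\Gamma$ consist of $\Gamma$ and its outside. Whatever the configuration in $U$, $\Gamma$ exists with probability at least $1-\delta$. Hence
\[
(1-\delta)\,\nu(\cE\,|\,\xi)\le\sum_\Gamma\nu(\Gamma\,|\,\xi)\,\nu(\cE\,|\,D_\Gamma)\le\nu(\cE\,|\,\xi).
\]
Let $\nu^+$ be $\nu$ conditioned on the outside of $U^+$ being positive. By Bayes' rule,
\[
\frac{\nu(\cE\,|\,D_\Gamma)}{\nu^+(\cE)}=\frac{\nu^+(D_\Gamma\text{ positive}\,|\,\cE)}{\nu^+(D_\Gamma\text{ positive})} .
\]
By \eqref{eq:incr} for the inner tube, this lies between $1-\delta$ and $(1-\delta)^{-1}$. So $\nu(\cE|\xi)/\nu^+(\cE)$ lies between $(1-\delta)^2$ and $(1-\delta)^{-2}$. Lemma~\ref{lem:rsw} gives $\delta\le1-c$ in general, and $\delta=O((r/R)^a)$ for concentric balls.
\end{proof}

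\begin{proof}[Proof of Lemma~\ref{lem:cross}]
Distinct crossing clusters of $\omega^*$ are separated by distinct crossing clusters of $\omega$. The two signs play the same role, so it suffices to count positive clusters. Say that the crossings are vertical and $V'$ is to the right of $V$.

Explore $V$ from the left, up to the leftmost crossing $\gamma_j$ of the $j$-th positive crossing cluster. The part of $V\cup V'$ to the right of $\gamma_j$ is unexplored. By monotonicity, its configuration dominates the one obtained in a rectangle three times as wide as $V$, centred at $V$, with a negative outside. In that rectangle, a chain of positive circuits runs along the horizontal middle line of $V$ with probability at least $c$. Such a chain joins $\gamma_j$ to the right side of $V$, and then there is no further crossing cluster.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mom}]
Let $V$ be a simply connected neighbourhood of the ball, of size $Cr$, which reaches the boundary in the second case. Given $(\sigma,\omega)$, the height in $V$ is a linear function $\sum_Ks_K\phi_K$ of the colours of the clusters $K$ of $\omega^*|_V$, with $|\phi_K|\le2$. If $K$ has diameter less than $r/10$, then $\phi_K$ is constant outside the region that $K$ encloses, and in the second case this constant is zero.

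The clusters of diameter at least $r/10$ contribute at most a constant times their number, which has an exponential tail by Lemma~\ref{lem:cross}. The smaller clusters that contribute to $h(\rho)$ are clusters of $\omega^*$, so their colours are independent. One of diameter about $d$ contributes $O(d^2/r^2)$, and the mean number of these is $O(r^2/d^2)$ by Lemma~\ref{lem:cross}. The variances are summable over dyadic $d\le r$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mult}]
(a) With probability at least $c$, barriers represent a set of generators of $H_1(S,\partial S)$, and then $\cA$ holds. On a torus, with probability at least $c$ there are enough alternating horizontal circuits for (RW) to give the period $2n$ a positive chance. The tightness of their number, from Lemma~\ref{lem:cross}, bounds this chance from below.

(b) Let $\cF$ be the event that the even diagonals of a given row of squares are positive. Such a row decouples its two sides. So, for two rows at distances $M_1$ and $M_2$,
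\[
\Zsp(\TT_{L,M_1+M_2})\,\PP(\cF_1\cap\cF_2)=\Zsp(\TT_{L,M_1})\,\PP(\cF)\cdot\Zsp(\TT_{L,M_2})\,\PP(\cF),
\]
each probability being taken on its own torus. It suffices to show that the probability of $\cF$, given any configuration at distance $M$ from the row, equals $p_L\exp(O(e^{-cM/L}))$, with $p_L$ depending only on $L$.

This is the argument for \eqref{eq:incr}, with one barrier on each side of the row. There are two bounded corrections: the density $w$, and a factor $2$ that depends on whether the two barriers are connected from outside. Both are constant once a negative circuit separates the row from each barrier. This has probability $1-O(e^{-cM/L})$, with or without conditioning on $\cF$.

(c) Argue in the same way with a column of squares. The barriers are now joined to the boundary, and any one of them implies $\cA$ and determines $w$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:norm}]
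By Lemma~\ref{lem:mult}(a), we may replace $Z$ by $\Zsp$ on $O\cup R$, $O\cup\bar O$ and $R\cup\bar R$. Let $\cF$ be the event that the even diagonals of all the squares along the cut are positive. It decouples the two sides, so
\[
\big(\Zsp(O\cup R)\,\PP(\cF)\big)^2=\Zsp(O\cup\bar O)\,\PP(\cF)\cdot\Zsp(R\cup\bar R)\,\PP(\cF).
\]
The three surfaces agree near the cut. So the three probabilities are comparable, by the argument for \eqref{eq:incr}.

It remains to consider the case where $v_O$ is summed over shifts. Then $\|v_O\|^2$ is proportional to $\sum_by_by'_b$, where $y_b$ and $y'_b$ are the partition functions of two cylinders whose ends differ in height by $b\in2\Z$. We have $y_b\le y_0$ by Cauchy--Schwarz. The sum $\sum_by_b'$ counts the configurations with one end positive and the other of either sign. By monotonicity and Lemma~\ref{lem:mult}(a), it is at most $Cy'_0$. So the summation over shifts changes $\|v_O\|$ by a bounded factor.
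\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bfk}]
Replace $\Delta$ by $\Delta+m$ with $m>0$, also in the definition of $\Lambda$. Given its values on the cut, the field in $O$ has the same law on both surfaces. The values on the cut are Gaussian, with inverse covariance $\frac{\pi g}2(\Lambda_O+\Lambda_{R_i})$. So the claim reduces to
\[
\frac{\det(\Delta_{O\cup R_2}+m)\,\det(\Delta_{R_1}+m)}{\det(\Delta_{O\cup R_1}+m)\,\det(\Delta_{R_2}+m)}=\operatorname{Det}\big((\Lambda_O+\Lambda_{R_2})(\Lambda_O+\Lambda_{R_1})^{-1}\big),
\]
where the right side is a Fredholm determinant.

Let $\mathsf H$ be the extension from the cut by solutions of $(\Delta+m)u=0$. Imposing Dirichlet conditions on the cut changes the resolvent by $\mathsf H(\Lambda_O+\Lambda_R)^{-1}\mathsf H^*$, and $\partial_m(\Lambda_O+\Lambda_R)=\mathsf H^*\mathsf H$. Hence the two sides have the same logarithmic derivative in $m$. Both tend to $1$ as $m\to\infty$: on the left the heat traces cancel up to $O(e^{-c/t})$, and on the right $\Lambda_{R_2}-\Lambda_{R_1}$ is exponentially small in $\sqrt m$.

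Finally, let $m\to0$. On a closed surface, $\det(\Delta+m)\sim m\det\Delta$, and the density of the mean height is asymptotic to $\frac12\sqrt{gm|S|}$. This gives the normalization of $\mathfrak m_S$.
\end{proof}

\end{document}
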